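\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\bR{\mathbb{R}}
\def\bC{\mathbb{C}}
\def\bB{\mathbb{B}}
\def\rd{\bR^d}
\def\cS{\mathcal{S}}
\def\cK{\mathcal{K}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\cC{\mathcal{C}}
\def\Sjo{M^{\infty,1}}
\def\Cb{C_{\mathrm{b}}}
\def\Cc{C^\infty_{\mathrm{c}}}
\def\Id{\mathrm{Id}}
\def\bt{\mathbf{t}}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Feynman's time slicing for Coulomb systems]{On the pointwise convergence of Feynman's time slicing approximation for Coulomb systems and other singular potentials}
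\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Feynman's original time-sliced integrals converge pointwise to the Schr\"odinger kernel for every atom and molecule, in real time and with unregularized Coulomb interactions. For every $t>0$ the convergence is uniform in both endpoints over the whole configuration space, collisions included. The error with $n$ slices is $O(n^{-1/2})$, and this rate is optimal for the hydrogen atom. We also prove locally uniform convergence for many-body interactions in a real-time analogue of the Kato class, built from $L^1$ and the Sj\"ostrand class. Finally, we show that Feynman's prescription can fail, and we find the exact threshold: in dimension $d\ge3$ it converges pointwise for all compactly supported potentials of H\"older--Zygmund regularity $\alpha$ if and only if $\alpha>d/2-1$.
\end{abstract}
\maketitle

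\section{Introduction}
In Feynman's formulation of quantum mechanics \cite{Feynman}, the amplitude for going from $y$ to $x$ in time $t$ is a limit of finite-dimensional oscillatory integrals. Take $\hbar=1$, unit masses and a real potential $V$ on $\bR^D$. With $\tau=t/n$, $x_0=y$ and $x_n=x$, these integrals are
\begin{equation}\label{eq feynman}
k_n(t,x,y)\coloneqq\lim_{\eps\downarrow0}\,(2\pi i\tau)^{-nD/2}\int e^{iS_n-\eps(|x_1|^2+\dots+|x_{n-1}|^2)}\,dx_1\cdots dx_{n-1},
\end{equation}
\[
S_n\coloneqq\sum_{j=1}^n\frac{|x_j-x_{j-1}|^2}{2\tau}-\tau\sum_{j=1}^{n-1}V(x_j).
\]
Feynman's claim is that $k_n(t,x,y)$ tends to the kernel $u(t,x,y)$ of $U(t)=e^{-it(H_0+V)}$, where $H_0=-\Delta/2$. The mathematics that grew out of this claim is surveyed in \cite{AHM,FujiwaraBook,NTbook}.

Setting $U_0(t)=e^{-itH_0}$, we recognize in $k_n$ the kernel of
\begin{equation}\label{eq En}
E_n(t)\coloneqq U_0(\tau)\big(e^{-i\tau V}U_0(\tau)\big)^{n-1}.
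\end{equation}
The kernels of the Trotter product and of its symmetric version are $k_n$ times $e^{-i\tau V(y)}$ and $e^{-i\tau(V(x)+V(y))/2}$ respectively. These factors tend to $1$ wherever $V$ is finite, and we omit them so that the endpoints may lie on singularities of $V$. Nelson \cite{Nelson} observed that the Trotter formula gives $E_n(t)\to U(t)$ strongly in $L^2$ for many potentials, including Coulomb ones. Strong convergence, however, gives no information on the numbers \eqref{eq feynman}, which are the subject of this paper.

\subsection{Gabor analysis and pointwise convergence}
Convergence of time-sliced kernels is known in two main settings. Fujiwara's theory \cite{Fujiwara80,FujiwaraBook}, which uses piecewise classical paths, covers smooth potentials of at most quadratic growth for short times. Nicola and Trapasso \cite{NT} proved that \eqref{eq feynman} converges locally uniformly for all $t>0$ if $V$ belongs to the \emph{Sj\"ostrand class} $\Sjo$ \cite{Sjostrand}. They also allow any quadratic Hamiltonian in place of $H_0$, away from exceptional times; see \cite{FNT} for those times. In the same setting Trapasso \cite{Trapasso} obtained a rate of convergence for a different family of approximations, and singled out the boundedness of the potential as a serious restriction for physics.

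We recall the definition of $\Sjo$. In every dimension let $\varphi(z)=e^{-|z|^2/2}$. A distribution $g\in\cS'(\bR^m)$ is in $\Sjo(\bR^m)$ if its Gabor transform $\cV g$ satisfies
\[
\|g\|_{\Sjo}\coloneqq\int\sup_z|\cV g(z,\xi)|\,d\xi<\infty,\qquad \cV g(z,\xi)\coloneqq\int g(w)\varphi(w-z)e^{-iw\cdot\xi}\,dw.
\]
Such functions are bounded and continuous. Neither setting therefore contains a square well or the hydrogen atom.

The Coulomb potential is the classical test case for path integrals. In imaginary time the sliced integrals for hydrogen are infinite, because $e^{\tau/|x|}$ is not locally integrable, and the treatment used in physics replaces \eqref{eq feynman} by a slicing in a path-dependent time \cite{DK,Kleinert}. In real time the factor $e^{i\tau/|x|}$ is discontinuous, so the Banach algebra method of \cite{NT,Trapasso} does not apply. Trotter error bounds for Coulomb systems are available in $L^2$ for regular initial data \cite{BGSL,FWS}. For one particle the exact kernel $u$ is bounded and continuous \cite{Yajima}, and sharp dispersive bounds are known \cite{GJZ}. We are not aware of an earlier proof that \eqref{eq feynman} converges for a Coulomb system, even for hydrogen.

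\subsection{The many-body Schr\"odinger equation}
We consider $N$ particles in $\rd$, so that $\bR^D=(\rd)^N$. Fix unit vectors $e_1,\dots,e_L\in\bR^N$ and define $P_\ell:\bR^D\to\rd$ by $P_\ell(x^1,\dots,x^N)=\sum_j e_\ell^jx^j$. Our potentials have the form
\begin{equation}\label{eq V}
V(x)=V_0(x)+\sum_{\ell=1}^Lv_\ell(P_\ell x).
\end{equation}
After a rescaling of the coordinates, this covers external potentials and pair interactions for particles of arbitrary masses.

To measure the singularities of a function $v$ on $\rd$ we set, for $s>0$,
\[
\kappa_v(s)\coloneqq\inf\big\{\|b\|_{\Sjo}+s^{-d/2}\|f\|_{L^1}:\ v=b+f\big\},
\]
and we introduce the class
\[
\cK(\rd)\coloneqq\Big\{v\in\Sjo(\rd)+L^1(\rd):\ \int_0^1\kappa_v(s)\,ds<\infty\Big\}.
\]
The quantity $\kappa_v(s)$ controls both $\|e^{s\Delta/2}|v|\|_\infty$ and $\|e^{is\Delta/2}v\|_\infty$, so $\cK$ can be viewed as a real-time version of the Kato class \cite{AS}. It is invariant under translations, dilations and multiplication by $\Sjo$. Besides $\Sjo$, it contains the following functions (Lemma \ref{lem examples}):
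\begin{itemize}
\item $|z|^{-\theta}$ for $0<\theta<\min\{2,d\}$, hence the Coulomb and Yukawa potentials in $\bR^3$;
\item compactly supported functions in $H^\alpha(\rd)$, for $\alpha>\max\{0,d/2-1\}$;
\item all of $L^1(\bR)$, and the characteristic function of a ball in $\bR^3$.
\end{itemize}

We call \eqref{eq V} \emph{admissible} if $V_0\in\Sjo(\bR^D)$ and $v_1,\dots,v_L\in\cK(\rd)$ are real-valued. We regard the components as part of the data and put
\[
\kappa_V(s)\coloneqq\|V_0\|_{\Sjo}+\sum_\ell\kappa_{v_\ell}(s).
\]
An admissible $V$ is infinitesimally form bounded (Lemma \ref{lem approx}), and $H_0+V$ denotes the form sum. For Coulomb systems this is the usual Hamiltonian with domain $H^2$.

\subsection{Discussion of the main results}
Let $u_0(t,x,y)=(2\pi it)^{-D/2}e^{i|x-y|^2/2t}$ be the free kernel. Our first result establishes Feynman's claim for all admissible potentials.

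\begin{theorem}\label{thm general}
Let $V$ be admissible and $T>0$. For $0<t\le T$ the operators $E_n(t)$ and $U(t)$ have continuous kernels
\[
k_n=u_0\,a_n,\qquad u=u_0\,a,
\]
and $k_n$ is given by \eqref{eq feynman} at every point. The amplitudes $a_n$ and $a$ are bounded uniformly in $n,t,x,y$. Moreover, $a_n\to a$ uniformly on $(0,T]\times\Omega$ for every compact set $\Omega\subset\bR^{2D}$.
\end{theorem}

For atoms and molecules the convergence is uniform on the whole space, and we determine its rate.

\begin{theorem}\label{thm coulomb}
Let $d=3$ and
\begin{equation}\label{eq coulomb}
V(x)=\sum_{\ell=1}^L\frac{q_\ell}{|P_\ell x-R_\ell|},\qquad q_\ell\in\bR,\quad R_\ell\in\bR^3.
\end{equation}
\begin{enumerate}[label=(\roman*)]
\item For every $T>0$ there is $C>0$, independent of the points $R_\ell$, such that
\[
\sup_{x,y\in\bR^{3N}}|k_n(t,x,y)-u(t,x,y)|\le C\,t^{-3N/2}\sqrt{t/n},\qquad 0<t\le T,\quad n\ge1.
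\]
\item Let $N=1$ and $V(x)=q/|x|$ with $q\ne0$. Then
\[
\limsup_{n\to\infty}\sqrt n\,|k_n(t,0,0)-u(t,0,0)|>0
\]
for all $t>0$, with at most finitely many exceptions in each bounded interval.
\end{enumerate}
\end{theorem}

Part (i) says that $E_n(t)\to U(t)$ in the norm of operators from $L^1$ to $L^\infty$. There is no restriction on the number of particles, on the sign or size of the charges, or on $T$.

One might now expect convergence for every bounded, compactly supported potential. This is false, and the class $\cK$ gives the exact threshold on the H\"older--Zygmund scale $\cC^\alpha$. Let $\bB$ be the open unit ball of $\rd$, and let $X^\alpha$ be the closure in $\cC^\alpha(\rd)$ of the real functions in $\Cc(\bB)$.

\begin{theorem}\label{thm threshold}
Let $N=1$, $d\ge3$ and $t>0$.
\begin{enumerate}[label=(\roman*)]
\item If $\alpha>d/2-1$, then $k_n(t,\cdot,\cdot)\to u(t,\cdot,\cdot)$ locally uniformly for every real, compactly supported $V\in\cC^\alpha(\rd)$.
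\item For any $x\ne y$ there is a real, compactly supported $V\in\cC^{d/2-1}(\rd)$ such that the sequence $k_n(t,x,y)$ does not converge.
\item If $0<\alpha<d/2-1$, then for every $V$ in a residual subset of $X^\alpha$ we have $\sup_n|k_n(t,x,y)|=\infty$ for a residual set of $(x,y)\in\bR^{2d}$.
\end{enumerate}
\end{theorem}

In three dimensions the critical H\"older exponent is thus $1/2$. In that case the exact kernel is bounded for all small $V\in X^\alpha$, by a theorem of Rodnianski and Schlag \cite{RS}. Hence the divergence in (iii) is produced by the time slicing itself, and bounds on the propagator do not imply bounds on \eqref{eq feynman}. Our use of potentials oscillating with the phase of the free kernel follows Goldberg and Visan \cite{GV}, whose counterexample to the dispersive estimate for $U(t)$ requires $\alpha<(d-3)/2$.

Let us outline the proofs. We expand \eqref{eq En} in powers of $e^{-i\tau V}-1$ and write each term as a Fresnel integral with the covariance of a Brownian bridge. Each factor is split into a Sj\"ostrand part and an integrable part, at a scale fixed by the time elapsed since the previous factor. Choosing between $\|\widehat V\|_{L^1}$ and $\|V\|_{L^1}$ according to the time gaps is an idea of Journ\'e, Soffer and Sogge \cite{JSS}. With several particles, one slice contains products of singular interactions along cycles, and we control them by Penrose's resummation \cite{Penrose} from the theory of the Mayer expansion. This gives a stability estimate that is uniform in $n$, and Theorem \ref{thm general} follows. For Theorem \ref{thm coulomb}, stability lets us smooth the Coulomb potential at the length $\sqrt\tau$, the scale also used in \cite{FWS}. The remaining error is that of a Riemann sum in the interaction times. We bound the total variation of its integrand uniformly in the velocity $(x-y)/t$.

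Throughout, $\hbar$ is fixed, the subdivision is uniform and $H_0$ is the free Hamiltonian. We do not treat the general quadratic Hamiltonians of \cite{NT,Trapasso}.

\section{Preliminary results}
\subsection{Notation}
We always assume $0<t\le T$ and write $\tau=t/n$. The letter $C$ denotes constants that may change from line to line and may depend on $T,d,N$ and the vectors $e_\ell$. The dot product is extended bilinearly to complex vectors, and $\Cb$ is the space of bounded continuous functions. We norm $\cC^\alpha=B^\alpha_{\infty,\infty}$ by $\|f\|_\infty+\sup_{h\ne0}|h|^{-\alpha}\|\Delta_h^mf\|_\infty$, where $\Delta_h^m$ is the finite difference of any fixed order $m>\alpha$. A superscript, as in $a_n^V$, indicates the potential.

\subsection{The Sj\"ostrand class and the class \texorpdfstring{$\cK$}{K}}
We use the following standard facts, for which see \cite{Grochenig} and \cite[Section 2.3]{Trapasso}. The space $\Sjo$ embeds continuously in $\Cb$, and the Fourier transform maps finite measures continuously into $\Sjo$. We have $\|gh\|_{\Sjo}\le C\|g\|_{\Sjo}\|h\|_{\Sjo}$, and invertible linear changes of variable act boundedly.

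With our window, the norm is invariant under translation and complex conjugation, and $\|g\otimes h\|_{\Sjo}=\|g\|_{\Sjo}\|h\|_{\Sjo}$. In particular $\|b\circ P_\ell\|_{\Sjo}\le C\|b\|_{\Sjo}$. If $\tau\|b\|_{\Sjo}\le K$, the exponential series gives
\begin{equation}\label{eq exp}
\begin{gathered}
\|e^{-i\tau b}\|_{\Sjo}\le C_K,\qquad \|e^{-i\tau b}-1\|_{\Sjo}\le C_K\tau\|b\|_{\Sjo},\\
e^{-i\tau b}-1+i\tau b=\tau bh\quad\text{with}\quad\|h\|_{\Sjo}\le C_K\tau\|b\|_{\Sjo}.
\end{gathered}
\end{equation}

The function $\kappa_v(s)$ is subadditive in $v$ and nonincreasing in $s$, while $s^{d/2}\kappa_v(s)$ is nondecreasing. For real $v$ it suffices to use real decompositions.

\begin{lemma}\label{lem examples}
The functions listed in Section 1.2 belong to $\cK$.
\end{lemma}
\begin{proof}
Let $s\le1$. Split the integral $|z|^{-\theta}=c_\theta\int_0^\infty\lambda^{\theta-1}\varphi(\lambda z)\,d\lambda$ at $\lambda=s^{-1/2}$. Since $\varphi(\lambda\,\cdot)$ is the Fourier transform of a probability measure and has $L^1$ norm $C\lambda^{-d}$, we get $\kappa_v(s)\le Cs^{-\theta/2}$. The Yukawa case follows because $e^{-|z|}$ has an integrable Fourier transform.

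Let $v\in H^\alpha$ have compact support, where we may assume $\alpha<d/2$. Choose $\chi\in\Cc$ with $\chi v=v$, and let $v'$ be the part of $v$ with frequencies $|\xi|\le1/s$. By the Cauchy--Schwarz inequality, $\|\chi v'\|_{\Sjo}\le Cs^{\alpha-d/2}$ and $\|\chi(v-v')\|_{L^1}\le Cs^\alpha$. Thus $\kappa_v(s)\le Cs^{\alpha-d/2}$.

If $v\in L^1(\bR)$, then $\kappa_v(s)\le s^{-1/2}\|v\|_{L^1}$. If $v$ is the characteristic function of a ball in $\bR^3$, then $|\widehat v(\xi)|\le C(1+|\xi|)^{-2}$. Its convolution $b$ with a normalized Gaussian of width $\delta$ satisfies $\|b\|_{\Sjo}\le C/\delta$ and $\|v-b\|_{L^1}\le C\delta$. Taking $\delta=s^{3/4}$ gives $\kappa_v(s)\le Cs^{-3/4}$.
\end{proof}

We record the Coulomb case. On $\bR^3$ let $v_\infty(z)=1/|z|$ and
\begin{equation}\label{eq vLambda}
v_\Lambda(z)\coloneqq\sqrt{2/\pi}\int_0^\Lambda\varphi(\lambda z)\,d\lambda,\qquad\Lambda>0.
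\end{equation}
The same formula with $\Lambda=\infty$ gives $v_\infty$. By Minkowski's inequality,
\begin{equation}\label{eq vLambda bounds}
\|v_\Lambda\|_{\Sjo}\le C\Lambda,\qquad\|v_\infty-v_\Lambda\|_{L^1}\le C\Lambda^{-2},\qquad\|v_\infty-v_\Lambda\|_{L^2}\le C\Lambda^{-1/2}.
\end{equation}

\begin{lemma}\label{lem approx}
An admissible $V$ is infinitesimally form bounded with respect to $H_0$. There are admissible potentials $W_\eps\in\Sjo(\bR^D)$ such that $\kappa_{V-W_\eps}\le3\kappa_V$ and, as $\eps\to0$, $\kappa_{V-W_\eps}\to0$ pointwise and $U^{W_\eps}(t)\to U^V(t)$ strongly.
\end{lemma}
\begin{proof}
Since $P_\ell P_\ell^\top=\Id$, the heat kernel gives $\|e^{-sH_0}|V|\|_\infty\le C\kappa_V(s)$. By the Schur test, the operator $|V|^{1/2}(H_0+\mu)^{-1}|V|^{1/2}$ has norm at most $\|(H_0+\mu)^{-1}|V|\|_\infty$. Hence
\begin{equation}\label{eq form}
\int|V||\psi|^2\le C\Big(\int_0^\infty e^{-\mu s}\kappa_V(s)\,ds\Big)\|(H_0+\mu)^{1/2}\psi\|_{L^2}^2,\qquad\mu>0.
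\end{equation}
Letting $\mu\to\infty$ proves the first claim.

For each $v=v_\ell$ choose a real decomposition $v=b_\eps+f_\eps$ with $\|b_\eps\|_{\Sjo}+\eps^{-d/2}\|f_\eps\|_{L^1}\le2\kappa_v(\eps)$, and define $W_\eps$ by replacing $v$ with $b_\eps$ in \eqref{eq V}. For $s\le\eps$ we have $\kappa_{f_\eps}(s)\le\kappa_v(s)+\|b_\eps\|_{\Sjo}\le3\kappa_v(s)$. For $s\ge\eps$,
\[
\kappa_{f_\eps}(s)\le2s^{-d/2}\eps^{d/2}\kappa_v(\eps)\le2\kappa_v(s).
\]
Since $\cS$ is dense in $L^1$, we have $\eps^{d/2}\kappa_v(\eps)\to0$, so $\kappa_{f_\eps}\to0$ pointwise. By \eqref{eq form} and dominated convergence, $V-W_\eps\to0$ in the norm of forms on $H^1$. This implies norm resolvent convergence, and therefore strong convergence of the unitary groups \cite[Theorems VIII.25 and VIII.21]{ReedSimon}.
\end{proof}

\subsection{Fresnel transforms}
For a real symmetric $m\times m$ matrix $G\ge0$, let $\cT_G$ be the Fourier multiplier on $\cS'(\bR^m)$ with symbol $e^{-i\xi\cdot G\xi/2}$. If $G>0$, it is the convolution with $(2\pi i)^{-m/2}(\det G)^{-1/2}e^{iw\cdot G^{-1}w/2}$. In all cases
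\begin{equation}\label{eq galilei}
\cT_G(e^{i\xi\cdot(\cdot)}F)(w)=e^{i\xi\cdot w-i\xi\cdot G\xi/2}\,(\cT_GF)(w-G\xi).
\end{equation}
We need bounds whose dependence on $m$ is explicit. The sharp form of part (i) below is due to Mazzucchi, Nicola and Trapasso \cite{MNT}.

\begin{lemma}\label{lem fresnel}
Let $g\in\Sjo(\bR^m)$.
\begin{enumerate}[label=(\roman*)]
\item The function $\cT_Gg(w)$ is jointly continuous in $G\ge0$ and $w\in\bR^m$, and $\|\cT_Gg\|_\infty\le e^{\tr G/2}\|g\|_{\Sjo}$.
\item Let $G>0$, let $\Pi:\bR^m\to\bR^{m'}$ be linear and onto, and let $f\in L^1(\bR^{m'})$. Then $\cT_G(g\cdot f\circ\Pi)\in\Cb$ and
\[
\|\cT_G(g\cdot f\circ\Pi)\|_\infty\le e^{\tr G/2}\det(2\pi\Pi G\Pi^\top)^{-1/2}\|g\|_{\Sjo}\|f\|_{L^1}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The inversion formula for the Gabor transform and \eqref{eq galilei} give
\[
\cT_Gg(w)=(2\pi)^{-m}\pi^{-m/2}\iint\cV g(z,\xi)\,e^{i\xi\cdot w-i\xi\cdot G\xi/2}\,\cT_G\varphi(w-z-G\xi)\,dz\,d\xi.
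\]
Diagonalizing $G$, we find $\|\cT_G\varphi\|_{L^1}=(2\pi)^{m/2}\det(\Id+G^2)^{1/4}\le(2\pi)^{m/2}e^{\tr G/2}$, and the bound follows. For fixed $\xi$ the function $\cT_G\varphi(w-\cdot-G\xi)$ depends continuously on $(G,w)$ in $L^1$. Dominated convergence in $\xi$ gives the continuity.

(ii) By density we may assume $f\in\cS$. Put $\Gamma=\Pi G\Pi^\top$, $Y=G\Pi^\top\Gamma^{-1}$ and
\[
G'\coloneqq G-Y\Gamma Y^\top=(\Id-Y\Pi)G(\Id-Y\Pi)^\top.
\]
Then $\Pi Y=\Id$, $0\le G'\le G$ and $G'\Pi^\top=0$. By \eqref{eq galilei} and Fourier inversion, $\cT_{G'}$ commutes with multiplication by $f\circ\Pi$. In the coordinates $w=Y\zeta+w'$ with $w'\in\ker\Pi$, the operator $\cT_{Y\Gamma Y^\top}$ is $\cT_\Gamma$ acting on $\zeta$. Since $\cT_G=\cT_{Y\Gamma Y^\top}\cT_{G'}$, we obtain
\[
\cT_G(g\cdot f\circ\Pi)(w)=\frac{(2\pi i)^{-m'/2}}{(\det\Gamma)^{1/2}}\int e^{i\zeta\cdot\Gamma^{-1}\zeta/2}f(\Pi w-\zeta)\,\cT_{G'}g(w-Y\zeta)\,d\zeta.
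\]
It remains to apply (i) to $G'$.
\end{proof}

\subsection{Amplitudes and the Brownian bridge}\label{sec bridge}
For $r,s\in[0,t]$ set
\[
\gamma(r)\coloneqq y+\frac rt(x-y),\qquad G(r,s)\coloneqq\min\{r,s\}-\frac{rs}{t}.
\]
Thus $G(r,s)$ is the covariance of each component of a standard Brownian bridge $X$ on $[0,t]$. For $\bt=(t_1,\dots,t_p)\in[0,t]^p$ let $G_\bt$ be the block matrix $(G(t_i,t_j)\Id_D)_{i,j}$. We define
\begin{equation}\label{eq A}
A(\bt;F_1,\dots,F_p)(x,y)\coloneqq\cT_{G_\bt}(F_1\otimes\dots\otimes F_p)\big(\gamma(t_1),\dots,\gamma(t_p)\big),
\end{equation}
and we say that this amplitude \emph{is defined} if $\cT_{G_\bt}(F_1\otimes\dots\otimes F_p)\in\Cb(\bR^{pD})$.

\begin{lemma}\label{lem kernel}
Let $0<t_1<\dots<t_p<t$ and $F_j\in L^\infty(\bR^D)$. If the amplitude $A$ in \eqref{eq A} is defined, then $u_0A$ is the kernel of
\begin{equation}\label{eq product}
U_0(t-t_p)F_p\cdots F_2\,U_0(t_2-t_1)F_1\,U_0(t_1).
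\end{equation}
At every point it is the limit, as $\eps\to0$, of the kernels obtained by replacing each $F_j$ with $F_j\varphi(\eps\,\cdot)$.
\end{lemma}
\begin{proof}
Put $t_0=0$, $t_{p+1}=t$, $z_0=y$, $z_{p+1}=x$ and $\zeta_j=z_j-\gamma(t_j)$. Completing the square, as for the density of the bridge, gives
\[
\prod_{j=1}^{p+1}u_0(t_j-t_{j-1},z_j,z_{j-1})=u_0(t,x,y)\,(2\pi i)^{-pD/2}(\det G_\bt)^{-1/2}e^{i\zeta\cdot G_\bt^{-1}\zeta/2}.
\]
This proves the first claim when $F_j\in L^1\cap L^\infty$. In general let $F=\bigotimes_jF_j$, and write $\varphi(\eps w)$ as the average of $e^{i\eps\eta\cdot w}$ over a standard Gaussian vector $\eta$. By \eqref{eq galilei}, $\cT_{G_\bt}(F\varphi(\eps\,\cdot))\to\cT_{G_\bt}F$ pointwise and boundedly. The corresponding operators converge strongly to \eqref{eq product}, and both claims follow.
\end{proof}

If all $F_j\in\Sjo$, the kernel formula extends to $0\le t_1\le\dots\le t_p\le t$, by Lemma \ref{lem fresnel}(i) and the strong continuity of $U_0$. This gives a short proof of the convergence theorem of \cite{NT} for the free Hamiltonian, in the form we need.

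\begin{lemma}\label{lem series}
Let $W\in\Sjo(\bR^D)$ be complex-valued. Put $A_p(\bt)=A(\bt;W,\dots,W)$, $A_0=1$ and $\nu_n=\tau\sum_{j=1}^{n-1}\delta_{j\tau}$, and define
\begin{equation}\label{eq series}
a_n^W=\sum_{p\ge0}\frac{(-i)^p}{p!}\int_{[0,t]^p}A_p\,d\nu_n^{\otimes p},\qquad a^W=\sum_{p\ge0}\frac{(-i)^p}{p!}\int_{[0,t]^p}A_p\,d\bt.
\end{equation}
Then $u_0a_n^W$ is the kernel of $E_n^W(t)$ and, if $W$ is real, $u_0a^W$ is the kernel of $U^W(t)$. Both amplitudes are continuous in $(t,x,y)$ and equal $1+O(t)$ uniformly in $n,x,y$. Moreover, $a_n^W\to a^W$ uniformly on $(0,T]\times\Omega$ for compact $\Omega$.
\end{lemma}
\begin{proof}
The function $A_p$ is symmetric in $\bt$, and $|A_p|\le(C\|W\|_{\Sjo})^p$ by Lemma \ref{lem fresnel}(i). Hence the $p$-th terms in \eqref{eq series} are bounded by $(Ct\|W\|_{\Sjo})^p/p!$. The first series comes from expanding all the exponentials in \eqref{eq En}, and the second is the Dyson series. After the substitution $\bt=t\bt'$, the function $A_p$ is continuous in $(t,\bt',x,y)\in[0,T]\times[0,1]^p\times\bR^{2D}$. Its Riemann sums in $\bt'$ therefore converge uniformly on $[0,T]\times\Omega$.
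\end{proof}

We shall bound determinants from below by the local nondeterminism of the bridge, in the sense of \cite{Berman}. We only need two elementary facts.
\begin{enumerate}[label=(B\arabic*)]
\item For jointly Gaussian vectors $Y_1,\dots,Y_p$, the determinant of the joint covariance is the product of the determinants of the conditional covariances of $Y_j$ given $Y_1,\dots,Y_{j-1}$. Conditioning on further jointly Gaussian variables decreases a conditional covariance.
\item Given the values of $X$ on a finite set $\Sigma$ of times, the conditional covariance of $X(r)$ is at least $\frac12\dist(r,\Sigma\cup\{0,t\})\,\Id$. Indeed, it equals $\delta\delta'(\delta+\delta')^{-1}\Id$, where $\delta$ and $\delta'$ are the distances from $r$ to the nearest points of $\Sigma\cup\{0,t\}$ on its two sides.
\end{enumerate}

\section{Proof of the main results}
\subsection{Preliminary estimates}
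Call $I\subset\{1,\dots,L\}$ \emph{independent} if the vectors $e_\ell$, $\ell\in I$, are linearly independent. In that case $P_I\coloneqq(P_\ell)_{\ell\in I}$ maps $\bR^D$ onto $\bR^{d|I|}$. For a function $F$ on $\bR^D$ and $s>0$ we set
\[
\|F\|_{(s)}\coloneqq\inf\sum_i s^{-d|I_i|/2}\|g_i\|_{\Sjo}\|f_i\|_{L^1}.
\]
The infimum runs over finite decompositions $F=\sum_ig_i\cdot f_i\circ P_{I_i}$ with $I_i$ independent, $g_i\in\Sjo(\bR^D)$ and $f_i\in L^1(\bR^{d|I_i|})$. When $I_i=\emptyset$ the factor $f_i$ is absent. Note that
\begin{equation}\label{eq module}
\|gF\|_{(s)}\le C\|g\|_{\Sjo}\|F\|_{(s)}.
\end{equation}

\begin{lemma}\label{lem multi}
Let $0=t_0<t_1<\dots<t_p<t$ and $s_j=\min\{t_j-t_{j-1},\,t-t_j\}$. There is $C_0>0$, independent of $p$, such that
\[
\|A(\bt;F_1,\dots,F_p)\|_\infty\le C_0^p\prod_{j=1}^p\|F_j\|_{(s_j)}.
\]
The amplitude is defined whenever the norms on the right are finite.
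\end{lemma}
\begin{proof}
By multilinearity we may take $F_j=g_j\cdot f_j\circ P_{I_j}$. Apply Lemma \ref{lem fresnel} with $g=\bigotimes g_j$, $f=\bigotimes f_j$ and $\Pi=\bigoplus P_{I_j}$. We have $\tr G_\bt\le pDT/4$. The matrix $\Pi G_\bt\Pi^\top$ is the covariance of the vectors $P_{I_j}X(t_j)$, where $X$ is a bridge in $\bR^D$. Conditioning the $j$-th vector on $X(t_1),\dots,X(t_{j-1})$, we obtain from (B1) and (B2)
\[
\det(\Pi G_\bt\Pi^\top)\ge\prod_j\det\big(\tfrac12s_jP_{I_j}P_{I_j}^\top\big)\ge C^{-p}\prod_js_j^{d|I_j|}.\qedhere
\]
\end{proof}

For $F$ with finite norms $\|F\|_{(s)}$ we define the continuous function
\[
a_n[F]\coloneqq1+\sum_{p=1}^{n-1}\ \sum_{0<j_1<\dots<j_p<n}A\big((j_1\tau,\dots,j_p\tau);F,\dots,F\big).
\]
If $F$ is bounded, Lemma \ref{lem kernel} shows that $u_0a_n[F]$ is the kernel of $U_0(\tau)((1+F)U_0(\tau))^{n-1}$.

\begin{lemma}\label{lem sum}
Let $\rho$ be nonincreasing and integrable on $(0,T]$. Suppose that $\|F\|_{(m\tau)}$ and $\|F'\|_{(m\tau)}$ are at most $\tau\rho(m\tau)$ for $1\le m\le n$. Then, with $C=C(\rho)$,
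\[
\|a_n[F]\|_\infty\le C,\qquad\|a_n[F]-a_n[F']\|_\infty\le C\sum_{m=1}^n\|F-F'\|_{(m\tau)}.
\]
\end{lemma}
\begin{proof}
Choose $\mu$ so large that $2C_0\int_0^Te^{-\mu s}\rho(s)\,ds\le1/2$. For $0\le i<j<n$ put $s_{ij}=\tau\min\{j-i,n-j\}$. For fixed $i$, each value $m\tau$ occurs at most twice, so
\begin{equation}\label{eq half}
\sum_{i<j<n}C_0e^{-\mu(j-i)\tau}\tau\rho(s_{ij})\le2C_0\sum_{m=1}^n\tau e^{-\mu m\tau}\rho(m\tau)\le\frac12.
\end{equation}
Apply Lemma \ref{lem multi} to the terms of order $p$, and insert the factor $e^{\mu T}\prod_{l=1}^pe^{-\mu(j_l-j_{l-1})\tau}\ge1$, where $j_0=0$. Summing over $j_p,j_{p-1},\dots,j_1$ in this order and using \eqref{eq half} gives $e^{\mu T}2^{-p}$. This proves the first bound.

For the difference, telescope each term of order $p$ into $p$ terms, each with one factor $F-F'$. The sum over the position of that factor is at most $\delta\coloneqq2C_0\sum_m\|F-F'\|_{(m\tau)}$. The total is thus at most $e^{\mu T}\delta\sum_pp\,2^{1-p}$.
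\end{proof}

The next lemma deals with several interactions acting in the same slice.

\begin{lemma}\label{lem slice}
If $V$ is admissible and $\tau\kappa_V(s)\le K$, then $\|e^{-i\tau V}-1\|_{(s)}\le C_K\tau\kappa_V(s)$.
\end{lemma}
\begin{proof}
Choose real decompositions $v_\ell=b_\ell+f_\ell$ with $\|b_\ell\|_{\Sjo}+s^{-d/2}\|f_\ell\|_{L^1}\le2\kappa_{v_\ell}(s)$. Put $b=V_0+\sum b_\ell\circ P_\ell$ and $h_\ell=(e^{-i\tau f_\ell}-1)\circ P_\ell$. Then $\|b\|_{\Sjo}\le C\kappa_V(s)$ and $e^{-i\tau V}=e^{-i\tau b}\prod_\ell(1+h_\ell)$.

To each $J\subset\{1,\dots,L\}$ associate the independent set
\[
I(J)=\big\{\ell\in J:\ e_\ell\notin\spn\{e_j:j\in J,\ j<\ell\}\big\}.
\]
For independent $I$ let $I^*=\{\ell\notin I:e_\ell\in\spn\{e_j:j\in I,\ j<\ell\}\}$. Then $I(J)=I$ if and only if $I\subset J\subset I\cup I^*$. Expanding the product over subsets $J$ and grouping according to $I(J)$ gives
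\[
\prod_{\ell=1}^L(1+h_\ell)=1+\sum_{\substack{I\ne\emptyset\\ \text{independent}}}\ \prod_{\ell\in I}h_\ell\prod_{\ell\in I^*}(1+h_\ell).
\]
For $\ell\in I^*$ the vector $P_\ell x$ is a linear function of $P_Ix$. Hence the term indexed by $I$ has the form $f_I\circ P_I$. Since $f_\ell$ is real, $|1+h_\ell|=1$, and so $|f_I((z_\ell)_{\ell\in I})|\le\prod_{\ell\in I}\tau|f_\ell(z_\ell)|$. Therefore
\[
\sum_{I\ne\emptyset}s^{-d|I|/2}\|f_I\|_{L^1}\le\prod_\ell\big(1+2\tau\kappa_{v_\ell}(s)\big)-1\le e^{2\tau\kappa_V(s)}-1.
\]
The claim follows from \eqref{eq exp} and the identity
\[
e^{-i\tau V}-1=(e^{-i\tau b}-1)+e^{-i\tau b}\sum_{I\ne\emptyset}f_I\circ P_I.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop stability}
Let $\rho$ be nonincreasing and integrable on $(0,T]$, and let $V$ be admissible with $\kappa_V\le\rho$. Then $E_n^V(t)$ has the continuous kernel $u_0a_n^V$, which is given by \eqref{eq feynman}, and $\|a_n^V\|_\infty\le C(\rho)$. If $W\in\Sjo(\bR^D)$ is admissible, $\kappa_{V-W}\le\rho$ and $\tau\|W\|_{\Sjo}\le K$, then
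\begin{equation}\label{eq stability}
\|a_n^V-a_n^W\|_\infty\le C(\rho,K)\int_0^T\kappa_{V-W}(s)\,ds.
\end{equation}
\end{proposition}
\begin{proof}
For $\tau\le s\le T$ we have $\tau\rho(s)\le\int_0^T\rho$. Thus Lemma \ref{lem slice} applies to $V$, to $V-W$ and, since $\kappa_W\le2\rho$, to $W$. Lemmas \ref{lem kernel} and \ref{lem multi} with $F_j=e^{-i\tau V}$ give \eqref{eq feynman}. We have $a_n^V=a_n[e^{-i\tau V}-1]$, which is bounded by Lemma \ref{lem sum}. By \eqref{eq exp} and \eqref{eq module},
\[
\|e^{-i\tau V}-e^{-i\tau W}\|_{(s)}=\|e^{-i\tau W}(e^{-i\tau(V-W)}-1)\|_{(s)}\le C\tau\kappa_{V-W}(s),\qquad\tau\le s\le T.
\]
Now \eqref{eq stability} follows from Lemma \ref{lem sum} and the monotonicity of $\kappa_{V-W}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm general}}
The statements on $k_n$ are contained in Proposition \ref{prop stability}. Take $W_\eps$ from Lemma \ref{lem approx}, and apply \eqref{eq stability} with $\rho=3\kappa_V$ and $K=1$. For $n\ge T\|W_\eps\|_{\Sjo}$ and all $t\le T$ we get
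\[
\|a_n^V-a_n^{W_\eps}\|_\infty\le\delta_\eps\coloneqq C\int_0^T\kappa_{V-W_\eps}(s)\,ds,
\]
and $\delta_\eps\to0$ by dominated convergence. By Lemma \ref{lem series}, the sequence $a_n^V$ is therefore uniformly Cauchy on each set $(0,T]\times\Omega$. Its limit $a$ is bounded and satisfies $\|a-a^{W_\eps}\|_\infty\le\delta_\eps$, so it is continuous. Finally, $u_0a^{W_\eps}$ is the kernel of $U^{W_\eps}(t)$, and these operators converge strongly to $U^V(t)$. Hence $u_0a$ is the kernel of $U^V(t)$. \qed

\subsection{Proof of Theorem \ref{thm coulomb}}
The main step is the estimate for the smoothed potential. We allow complex charges, which will be needed for the lower bound.

\begin{proposition}\label{prop riemann}
Let $d=3$, $\Lambda=\tau^{-1/2}$ and $W(x)=\sum_\ell q_\ell\,v_\Lambda(P_\ell x-R_\ell)$, where $q_\ell\in\bC$ and $|q_\ell|\le q_*$. Then $\|a_n^W-a^W\|_\infty\le C\sqrt\tau$, with $C$ depending only on $T$, $L$ and $q_*$.
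\end{proposition}
\begin{proof}
Fix $x$ and $y$. No constant below depends on them or on $p$.

\smallskip
\emph{Step 1: reduction to a total variation.} For a Lipschitz function $h$ on $[0,t]$,
\[
\Big|\int h\,d\nu_n-\int_0^th\,dr\Big|\le\tau\Big(|h(0)|+\int_0^t|h'|\,dr\Big).
\]
In \eqref{eq series} we replace $\nu_n$ by Lebesgue measure in one variable at a time. The functions $A_p$ are symmetric, and Step 2 shows that they are Lipschitz in each variable. Hence
\begin{equation}\label{eq TV}
|a_n^W-a^W|\le\tau\sum_{p\ge0}\frac1{p!}\max_\omega\int_{[0,t]^p}\Big(|A_{p+1}(0,\bt)|+\int_0^t|\partial_rA_{p+1}(r,\bt)|\,dr\Big)d\omega(\bt),
\end{equation}
where $\omega$ ranges over products of $p$ measures, each equal to $\nu_n$ or to Lebesgue measure. To estimate the integrand we may assume $t_1\le\dots\le t_p$. We write $t_0=r$, which can lie anywhere in $[0,t]$, and $\sigma=\sigma(r)=G(r,r)$.

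\smallskip
\emph{Step 2: Gaussian potentials.} By \eqref{eq vLambda},
\begin{equation}\label{eq AB}
A_{p+1}(r,\bt)=(2/\pi)^{(p+1)/2}\sum_{\ell_0,\dots,\ell_p}q_{\ell_0}\cdots q_{\ell_p}\int_{[0,\Lambda]^{p+1}}B\,d\lambda_0\cdots d\lambda_p,
\end{equation}
where $B$ is the amplitude \eqref{eq A} of the functions $\varphi(\lambda_j(P_{\ell_j}\cdot-R_{\ell_j}))$ at the times $t_0,\dots,t_p$. For $0\le i,j\le p$ put
\[
w_j=\lambda_j\big(P_{\ell_j}\gamma(t_j)-R_{\ell_j}\big)\in\bR^3,\qquad M_{ij}=\lambda_i\lambda_j(e_{\ell_i}\cdot e_{\ell_j})\,G(t_i,t_j).
\]
The real matrix $M$ is positive semidefinite. We let it act on $(\bC^3)^{p+1}$ blockwise and set $Z=\Id+iM$ and $\zeta=Z^{-1}w$; determinants and traces refer to matrices of size $p+1$. Writing each $\varphi$ as a Fourier integral, we find
\[
B=(2\pi)^{-3(p+1)/2}\int e^{i\eta\cdot w-\eta\cdot Z\eta/2}\,d\eta=(\det Z)^{-3/2}e^{-w\cdot Z^{-1}w/2},
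\]
with the principal power taken for each eigenvalue of $Z$. Since $\operatorname{Re}Z^{-1}=(\Id+M^2)^{-1}$, we have
\begin{equation}\label{eq modB}
|B|=|\det Z|^{-3/2}e^{-|\zeta|^2/2}.
\end{equation}

A dot will denote $\partial_r$. The function $B$ is continuous in $r$, and for $r\notin\{t_1,\dots,t_p\}$
\[
\dot B=B\Big(-\frac{3i}2\tr(Z^{-1}\dot M)-\dot w_0\cdot\zeta_0+\frac i2\,\zeta\cdot\dot M\zeta\Big).
\]
Let $S=\lambda_0+\dots+\lambda_p$. Only row $0$ and column $0$ of $\dot M$ are nonzero, and $|\dot M_{0j}|\le\lambda_0\lambda_j$. Thus $\dot M$ has trace norm at most $2\lambda_0S$. As $\|Z^{-1}\|\le1$, we get from \eqref{eq modB}
\begin{equation}\label{eq Bdot0}
|\dot B|\le C|\det Z|^{-3/2}\big(\lambda_0S+|\dot w_0|(1+|\zeta|)^{-2}\big).
\end{equation}

The velocity $\dot w_0$ is unbounded as $x$ and $y$ vary, so we must use the decay in $\zeta$. From $w=Z\zeta$ and $0\le G(r,t_j)\le\sigma$ we have $|w_0|\le(1+\lambda_0S\sigma)|\zeta|$. To separate $\lambda_0$ from the other parameters, put
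\[
S_0=\lambda_0+\Lambda^{3/4},\qquad\vartheta=\prod_{j=1}^p(1+\lambda_j^{1/4}).
\]
Then $S\le\vartheta S_0$, and so $|w_0|/(1+\lambda_0S_0\sigma)\le\vartheta|\zeta|$. Hence \eqref{eq Bdot0} gives
\begin{equation}\label{eq Bdot}
|\dot B|\le C\vartheta^2|\det Z|^{-3/2}\,\Phi,\qquad\Phi\coloneqq\lambda_0S_0+|\dot w_0|\Big(1+\frac{|w_0|}{1+\lambda_0S_0\sigma}\Big)^{-2}.
\end{equation}
The function $\Phi$ does not depend on $t_j$, $\lambda_j$ or $\ell_j$ for $j\ge1$.

\smallskip
\emph{Step 3: the determinant.} Since $M\ge0$, we have $|\det Z|\ge2^{-(p+1)/2}\det(\Id+M)$. The matrix $\Id+M$ is the covariance of the variables $Y_j=\lambda_je_{\ell_j}\cdot X(t_j)+\xi_j$, where $X$ is a bridge in $\bR^N$ and the $\xi_j$ are standard normal variables, independent of each other and of $X$. The variance of $Y_0$ is $1+\lambda_0^2\sigma$. For $j\ge1$ we condition $Y_j$ on all $X(t_i)$ and $\xi_i$ with $i<j$. Then (B1) and (B2) give
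\[
\det(\Id+M)\ge(1+\lambda_0^2\sigma)\prod_{j=1}^p\big(1+\tfrac12\lambda_j^2s_j\big),\qquad s_j\coloneqq\dist\big(t_j,\{0,t,r,t_1,\dots,t_{j-1}\}\big).
\]
For $0\le s\le T$,
\[
\int_0^\Lambda(1+\lambda^{1/4})^2\big(1+\tfrac12\lambda^2s\big)^{-3/2}d\lambda\le C\min\{\Lambda^{3/2},s^{-3/4}\}\le C(s+\tau)^{-3/4}.
\]
Let $J_r(\bt)=\prod_{j=1}^p(s_j+\tau)^{-3/4}$, extended to $[0,t]^p$ as a symmetric function. Integrating \eqref{eq modB} and \eqref{eq Bdot} as in \eqref{eq AB}, we obtain
\begin{equation}\label{eq Abounds}
|A_{p+1}(0,\bt)|\le C^{p+1}\Lambda\,J_0(\bt),\qquad|\partial_rA_{p+1}(r,\bt)|\le C^{p+1}\Psi(r)\,J_r(\bt),
\end{equation}
where
\[
\Psi(r)\coloneqq\sum_{\ell_0}\int_0^\Lambda(1+\lambda_0^2\sigma)^{-3/2}\,\Phi\,d\lambda_0.
\]

\smallskip
\emph{Step 4: integration in $r$.} We claim that
\begin{equation}\label{eq Psi}
\int_0^t\Psi(r)\,dr\le C\Lambda.
\end{equation}
Fix $\ell_0$ and $\lambda_0$, and set $\Theta=1+\lambda_0S_0\min\{T,\lambda_0^{-2}\}$. Since $\sigma(r)\ge\frac12\min\{r,t-r\}$, the first term of $\Phi$ contributes
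\[
\lambda_0S_0\int_0^t(1+\lambda_0^2\sigma)^{-3/2}dr\le C\Theta.
\]
For the second term, note that $1+\lambda_0S_0\sigma\le\Theta(1+\lambda_0^2\sigma)$. Moreover, $w_0$ is affine in $r$, so $|w_0(r)|\ge|\dot w_0||r-r_*|$ for some $r_*\in\bR$, and
\[
\int_\bR|\dot w_0|\big(1+|w_0(r)|/h\big)^{-2}dr\le2h,\qquad h>0.
\]
For each integer $m\ge0$, the set where $2^m\le1+\lambda_0^2\sigma<2^{m+1}$ therefore contributes at most $2^{-3m/2}\,2^{m+2}\Theta$. The sum over $m$ is at most $C\Theta$.

Finally, $\min\{T\lambda_0,\lambda_0^{-1}\}\le T^{1/8}\lambda_0^{-3/4}$, so $\Theta\le2+T^{1/8}(\Lambda/\lambda_0)^{3/4}$. Integrating over $\lambda_0\in(0,\Lambda]$ proves \eqref{eq Psi}.

\smallskip
\emph{Step 5: integration in $\bt$.} Suppose that each coordinate of $\bt$ is increased by an amount in $[0,\tau]$, staying in $[0,t]$. The same is then true of the increasing rearrangement of $\bt$. Thus each $s_j$ changes by at most $\tau$, and $J_r$ changes by a factor of at most $2^p$. Spreading each atom $\tau\delta_{j\tau}$ of $\nu_n$ over $[j\tau,(j+1)\tau]$, we get
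\[
\frac1{p!}\int J_r\,d\omega\le2^p\int_{0<t_1<\dots<t_p<t}\ \prod_{j=1}^ps_j^{-3/4}\,d\bt.
\]
On this simplex $\sum_js_j\le t$, so for any $\mu>0$ we may insert the factor $e^{\mu T}\prod_je^{-\mu s_j}\ge1$. The number $s_j$ equals $|t_j-r|$, or $t-t_j$, or the distance from $t_j$ to its predecessor in $0,t_1,\dots,t_p$. Integrating in $t_p,\dots,t_1$ in this order, we find, uniformly in $r$,
\begin{equation}\label{eq J}
\frac1{p!}\int J_r\,d\omega\le e^{\mu T}\Big(8\int_0^\infty e^{-\mu s}s^{-3/4}ds\Big)^p=e^{\mu T}(C\mu^{-1/4})^p.
\end{equation}
Insert \eqref{eq Abounds}, \eqref{eq Psi} and \eqref{eq J} into \eqref{eq TV}, and fix $\mu$ so large that the series converges. The result is $|a_n^W-a^W|\le C\tau\Lambda=C\sqrt\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm coulomb}(i)]
Fix $t$ and $n$, and let $W$ be as in Proposition \ref{prop riemann}, with the charges of \eqref{eq coulomb}. By \eqref{eq vLambda bounds}, $\|W\|_{\Sjo}\le C\tau^{-1/2}$ and
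\begin{equation}\label{eq kappaVW}
\kappa_V(s)\le Cs^{-1/2},\qquad\kappa_{V-W}(s)\le C\min\{s^{-1/2},\tau s^{-3/2}\}.
\end{equation}
For the second bound we use the $L^1$ estimate when $s\ge\tau$ and subadditivity when $s\le\tau$. In particular $\int_0^T\kappa_{V-W}\le C\sqrt\tau$.

Keep $W$ fixed, and apply \eqref{eq stability} with $\rho(s)=Cs^{-1/2}$, $K=C\sqrt T$ and any number $n'\ge n$ of slices. This gives $\|a_{n'}^V-a_{n'}^W\|_\infty\le C\sqrt\tau$. Taking $n'=n$, and then letting $n'\to\infty$, we get
\[
\|a_n^V-a_n^W\|_\infty+\|a^V-a^W\|_\infty\le C\sqrt\tau.
\]
Together with Proposition \ref{prop riemann}, this yields $\|a_n^V-a^V\|_\infty\le C\sqrt\tau$. It remains to multiply by $|u_0|=(2\pi t)^{-3N/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm coulomb}(ii)]
Write $v=v_\infty$. All amplitudes are now evaluated at $x=y=0$. By scaling in \eqref{eq feynman}, the amplitude $a_n$ for the potential $qv$ at time $t$ equals the one for $zv$ at time $1$, where $z=q\sqrt t$. The same holds for the limit $a$. So let $t=1$ and $\tau=1/n$, and consider the polynomials
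\[
Q_n(z)\coloneqq a_n[-i\tau zv],\qquad z\in\bC.
\]
Here $N=L=1$, so $\|F\|_{(s)}\le C\kappa_F(s)$. Constants below are uniform for bounded $z$.

We first show that
\begin{equation}\label{eq linearize}
|a_n^{zv}-Q_n(z)|\le Cn^{-1}\log(n+1),\qquad z\in\bR.
\end{equation}
For $\tau\le s\le1$ put $b=zv_{1/\sqrt s}$ and $f=zv-b$. Then
\[
e^{-i\tau zv}-1+i\tau zv=(e^{-i\tau b}-1+i\tau b)+h,\qquad|h|\le\tau^2(f^2+|bf|).
\]
By \eqref{eq exp} and \eqref{eq vLambda bounds}, the term in parentheses on the right has $\Sjo$ norm at most $C\tau^2/s$, and $\|h\|_{L^1}\le C\tau^2s^{1/2}$. The left side thus has $\|\cdot\|_{(s)}$ norm at most $C\tau^2/s$, and Lemma \ref{lem sum} gives \eqref{eq linearize}.

Next we show that $Q_n$ converges at the rate $n^{-1/2}$ for complex $z$. Let $W=v_{\sqrt n}$, $n'\ge n$ and $\tau'=1/n'$. By \eqref{eq exp}, \eqref{eq module} and \eqref{eq kappaVW},
\[
\|e^{-i\tau'zW}-1+i\tau'zv\|_{(s)}\le C\tau'\big(\kappa_{v-W}(s)+n^{-1/2}s^{-1/2}\big).
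\]
Lemma \ref{lem sum} gives $|Q_{n'}(z)-a_{n'}^{zW}|\le Cn^{-1/2}$. By Lemma \ref{lem series} and Proposition \ref{prop riemann}, it follows that $\limsup_{n'\to\infty}|Q_{n'}(z)-Q_n(z)|\le Cn^{-1/2}$. Hence $Q_n$ converges locally uniformly to an entire function $Q$, and the entire functions $\sqrt n\,(Q_n-Q)$ are locally uniformly bounded. By \eqref{eq linearize}, $Q(z)=a^{zv}$ for real $z$.

We now compute the derivative at $0$. For $\sigma>0$,
\[
\cT_{\sigma\Id}v(0)=\sqrt{2/\pi}\int_0^\infty(1+i\sigma\lambda^2)^{-3/2}d\lambda=\sqrt{2/\pi}\,(i\sigma)^{-1/2}.
\]
Thus $Q_n'(0)=c\,\Sigma_n$ with $c\ne0$, where $\Sigma_n=\sum_{j=1}^{n-1}(j(n-j))^{-1/2}$. This is a Riemann sum for $\int_0^1(r(1-r))^{-1/2}dr=\pi$, so $Q'(0)=c\pi$. Since the integrand is convex,
\[
\Sigma_n\le\int_{1/(2n)}^{1-1/(2n)}\frac{dr}{\sqrt{r(1-r)}}\le\pi-\sqrt{8/n}.
\]
By Montel's theorem, a subsequence of $\sqrt n\,(Q_n-Q)$ converges to an entire function whose derivative at $0$ has modulus at least $\sqrt8\,|c|$. This function has finitely many zeros in each bounded set. At any other real $z$, \eqref{eq linearize} gives $\limsup_n\sqrt n\,|a_n^{zv}-a^{zv}|>0$.
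\end{proof}

\subsection{Proof of Theorem \ref{thm threshold}}
Part (i) follows from Theorem \ref{thm general} and Lemma \ref{lem examples}, because a compactly supported function in $\cC^\alpha$ belongs to $H^{\alpha'}$ for every $\alpha'<\alpha$.

For the other parts fix $t>0$. If $V$ is real, continuous and supported in $\overline\bB$, then $e^{-i\tau V}-1\in L^1$. By Lemmas \ref{lem kernel} and \ref{lem multi}, the limit \eqref{eq feynman} exists and equals $u_0a_n[e^{-i\tau V}-1]$, which is a finite sum of absolutely convergent integrals. In particular, for fixed $n$ the function $k_n^V(t,x,y)$ is jointly continuous in $(V,x,y)$, with the supremum norm on $V$.

The counterexamples come from a small potential that cancels the phase of the first free step.

\begin{lemma}\label{lem resonance}
Let $d\ge3$ and $x\ne y$. Let $V,\chi\in\Cc(\bB)$ be real, and put
\[
W_n(z)\coloneqq2\tau^{d/2-1}\chi(z)\cos\frac{|z-y|^2}{2\tau},\qquad c_d\coloneqq-i(2\pi i)^{-d/2}.
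\]
Then
\[
\lim_{n\to\infty}k_n^{V+W_n}(t,x,y)=u^V(t,x,y)+c_d\,\big(U^V(t)\chi\big)(x).
\]
\end{lemma}
\begin{proof}
Write $\mathsf E_j=E_j^V(j\tau)$ and $\mathsf E_j'=E_j^{V+W_n}(j\tau)$, and let $\mathsf k_j$ be the kernel of $\mathsf E_j$. Put $F=e^{-i\tau(V+W_n)}-e^{-i\tau V}$. This function is supported in $\supp\chi$, and $F=-i\tau W_n+o(\tau^{d/2})$ uniformly. Telescoping twice gives
\[
\mathsf E_n'=\mathsf E_n+\sum_{j=1}^{n-1}\mathsf E_{n-j}F\,\mathsf E_j+\sum_{\substack{j,l\ge1\\ j+l<n}}\mathsf E_lF\,\mathsf E'_{n-j-l}F\,\mathsf E_j.
\]
All the kernels are continuous, so we may evaluate this identity at $(x,y)$. With $\phi_j=F\,\mathsf k_j(\cdot,y)$ and $\psi_l=F\,\mathsf k_l(x,\cdot)$, it becomes
\begin{equation}\label{eq duhamel}
\begin{split}
k_n^{V+W_n}(t,x,y)=\mathsf k_n(x,y)&+\sum_{1\le j\le n/2}\int\mathsf k_{n-j}(x,z)\phi_j(z)\,dz\\
&+\sum_{1\le l<n/2}\int\psi_l(z)\mathsf k_{n-l}(z,y)\,dz+\sum_{j+l<n}\int\psi_l\,\mathsf E'_{n-j-l}\phi_j\,dz.
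\end{split}
\end{equation}
By Lemma \ref{lem series}, $|\mathsf k_j|\le C(j\tau)^{-d/2}$, and hence $|\phi_j|+|\psi_j|\le Cj^{-d/2}\mathbf 1_\bB$. Since the operators $\mathsf E'_m$ are unitary, the terms of the three sums are bounded by $Cj^{-d/2}$, $Cl^{-d/2}$ and $C(jl)^{-d/2}$ respectively. As $d\ge3$, we may pass to the limit term by term.

For fixed $j$ and $l$, Lemma \ref{lem series} gives, uniformly in $z$,
\begin{align*}
\phi_j(z)&=c_d\,j^{-d/2}\chi(z)\sum_\pm e^{\frac i{2\tau}(|z-y|^2/j\,\pm\,|z-y|^2)}+o(1),\\
\psi_l(z)&=c_d\,l^{-d/2}\chi(z)\sum_\pm e^{\frac i{2\tau}(|z-x|^2/l\,\pm\,|z-y|^2)}+o(1).
\end{align*}
Because $x\ne y$, all these phases are nonconstant polynomials, except the one in $\phi_1$ with the minus sign, which vanishes. By the Riemann--Lebesgue lemma, $\phi_1\to c_d\chi$ weakly in $L^2(\bB)$, while all the other $\phi_j$ and all the $\psi_l$ tend weakly to $0$.

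For fixed $m\ge0$, Lemma \ref{lem series} also gives $\mathsf k_{n-m}\to u^V(t,\cdot,\cdot)$ locally uniformly. The first three terms on the right of \eqref{eq duhamel} therefore converge to the claimed limit. In the last sum we may replace $\mathsf E'_{n-j-l}$ by $\mathsf E_{n-j-l}$, since their difference has norm at most $t\|W_n\|_\infty\to0$. The operators $\mathbf 1_\bB\mathsf E_{n-j-l}\mathbf 1_\bB$ converge in Hilbert--Schmidt norm, so $\mathbf 1_\bB\mathsf E_{n-j-l}\phi_j$ converges strongly in $L^2$. Since $\psi_l\to0$ weakly, each term of the last sum tends to $0$.
\end{proof}

Derivatives of $W_n$ of order $m$ are $O(n^{m+1-d/2})$. It follows that
\begin{equation}\label{eq Wn}
\|\Delta_h^dW_n\|_\infty\le Cn^{1-d/2}\min\{1,n|h|\}^d,
\end{equation}
and that $W_n\to0$ in $\cC^\alpha$ whenever $0<\alpha<d/2-1$.

\begin{proof}[Proof of Theorem \ref{thm threshold}(ii)]
Let $\beta=d/2-5/4$ and $r_0=(d+1)/2$. We first check that, for fixed $\chi\in\Cc$, $U^V(t)\chi\to U_0(t)\chi$ uniformly as real $V\in\Cc(\bB)$ tends to $0$ in $\cC^\beta$.

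Multiplication by $V$ has norm at most $C_r\|V\|_{\cC^\beta}$ on $H^r$ for $0\le r<\beta$ \cite[Section 2.8.2]{Triebel}. Note that $r_0-2<\beta$. For small $V$, the operator $1+H_0+V$ is therefore an isomorphism $H^{r+2}\to H^r$, with uniform bounds, for $r=0$ and for the nonnegative numbers among $r_0-2,r_0-4,\dots$. It commutes with $U^V(t)$. Hence $U^V(t)$ is uniformly bounded on $H^2$, then on $H^r$ for $0\le r\le2$ by interpolation, and then on $H^{r_0}$. Interpolating with $\|U^V(t)-U_0(t)\|_{L^2\to L^2}\le t\|V\|_\infty$ gives convergence in $H^{r_0-1/4}\subset\Cb$, as claimed.

Choose a real $\chi\in\Cc(\bB)$ with $|c_d\,U_0(t)\chi(x)|=4$. Then there is $\delta>0$ such that $|c_d\,U^V(t)\chi(x)|>3$ for all real $V\in\Cc(\bB)$ with $\|V\|_{\cC^\beta}<\delta$. All kernels below are evaluated at $(t,x,y)$. We construct integers $n_m,n_m'\ge m$, with $n_{m+1}\ge2n_m$, such that the sums $V^{(m)}=W_{n_1}+\dots+W_{n_m}$ satisfy
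\begin{equation}\label{eq induction}
\|V^{(m)}\|_{\cC^\beta}<\delta,\qquad\big|k_{n_j}^{V^{(m)}}-k_{n_j'}^{V^{(m)}}\big|>2\quad\text{for }1\le j\le m.
\end{equation}

Start from $V^{(0)}=0$. Given $V'=V^{(m-1)}$, use Lemma \ref{lem series} to choose $n'_m\ge m$ with $|k_{n_m'}^{V'}-u^{V'}|<1$. By Lemma \ref{lem resonance} and continuity in the potential,
\[
\lim_{n\to\infty}\big|k_n^{V'+W_n}-k_{n_m'}^{V'+W_n}\big|>2.
\]
The inequalities \eqref{eq induction} at stage $m-1$ are strict, so they remain true for $V'+W_n$ when $n$ is large. Any sufficiently large $n_m$ thus completes the step.

The series $V=\sum_mW_{n_m}$ converges uniformly and is supported in $\supp\chi$. Summing \eqref{eq Wn} over the lacunary sequence $n_m$ gives $\|\Delta_h^dV\|_\infty\le C|h|^{d/2-1}$, so $V\in\cC^{d/2-1}$. Letting $m\to\infty$ in \eqref{eq induction}, we get $|k_{n_j}^V-k_{n_j'}^V|\ge2$ for every $j$. Hence $k_n^V(t,x,y)$ is not a Cauchy sequence.
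\end{proof}

\begin{proof}[Proof of Theorem \ref{thm threshold}(iii)]
For $x\ne y$ and $m\in\mathbb N$, the set
\[
\mathcal O(x,y,m)=\Big\{V\in X^\alpha:\ \sup_n|k_n^V(t,x,y)|>m\Big\}
\]
is open. We show that it is dense. Let $V\in\Cc(\bB)$ be real. By \eqref{eq series}, the function $z\mapsto a^{zV}(t,x,0)$ is entire and equals $1$ at $z=0$. After replacing $V$ by $zV$, with $z$ real and arbitrarily close to $1$, we may therefore assume $u^V(t,x,0)\ne0$. Then $U^V(t)\chi(x)\ne0$ for some real $\chi\in\Cc(\bB)$. Multiplying $\chi$ by a large constant, we make the limit in Lemma \ref{lem resonance} larger than $m$ in modulus. Thus $V+W_n\in\mathcal O(x,y,m)$ for large $n$, and $W_n\to0$ in $X^\alpha$. This proves the density.

Intersect these sets over all $m$ and over a countable dense set of pairs $(x,y)$ with $x\ne y$. The result is a residual subset of $X^\alpha$. For $V$ in this subset, the set of $(x,y)$ where $\sup_n|k_n^V(t,x,y)|=\infty$ is dense. It is a $G_\delta$ set because each $k_n^V$ is continuous, so it is residual.
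\end{proof}

\end{document}
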